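# Compact real algebraic surfaces have finite Pythagoras number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finitely generated $\mathbb R$-algebra whose set of real points is compact. We prove that the Pythagoras number of $A$ is finite if and only if this set has dimension at most two. This disproves a conjecture of Ouyang, Song and Zhang. On every smooth compact surface 118 squares suffice, and on the torus the exact number is 4. In any dimension $n$, strictly positive elements are sums of $O(2^n)$ squares, without denominators.

## 1. Introduction

The *Pythagoras number* $P(A)$ of a commutative ring $A$ is the least $k\le\infty$ such that every sum of squares in $A$ is a sum of $k$ squares. For a finitely generated $\mathbb R$-algebra $A$, let $X_A=\operatorname{Hom}_{\mathbb R}(A,\mathbb R)$ be its set of real points, with the Euclidean topology.

### Previous results

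Choi, Dai, Lam and Reznick [CDLR] began the study of when $P(A)$ is finite in 1982. They proved that $P(A)<\infty$ if $\dim A\le1$, and that $P(\mathbb R[x,y])=\infty$. Their results also give $P(A)=\infty$ whenever $\dim X_A\ge3$.

Dimension two has remained open. Further surfaces with $P(A)=\infty$ were found in [BK], [OSZ] and [BGK]. To my knowledge, no finitely generated example with $\dim X_A=2$ and $P(A)<\infty$ was known. (Kowalczyk [K] proved $P=4$ for the ring of regular functions on $\mathbb R^2$, which is not finitely generated.) Ouyang, Song and Zhang proved finiteness for $\dim X_A\le1$ and proposed the following.

**Conjecture** [OSZ, Conjecture 1]. *$P(A)<\infty$ if and only if $\dim X_A<2$.*

When $X_A$ is compact, strong existence theorems are known.

- Strictly positive elements are sums of squares (Schmüdgen [Schm]).
- On nonsingular surfaces, nonnegative elements are sums of squares (Scheiderer [Sche]). Dritschel, Klep, McCullough and Volčič [DKMV] extended this to matrices.

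These statements do not bound the number of squares. For the torus, Dritschel [Dr] states a bound that grows with the degree; see also the addendum [DKMV]. Pfister's bound of $2^n$ squares [Pf] is independent of the degree, but requires denominators.

### New results

**Theorem 1.** *Let $A$ be a finitely generated $\mathbb R$-algebra with $X_A$ compact.*

*(a) $P(A)<\infty$ if and only if $\dim X_A\le2$.*

*(b) If $A$ is regular of Krull dimension at most 2, then every $f\in A$ that is nonnegative on $X_A$ is a sum of 118 squares.*

Thus every compact real surface, singular or not, is a counterexample to the conjecture. The main ingredient is a version of Schmüdgen's theorem whose number of squares is within a constant factor of Pfister's.

**Theorem 2.** *Let $A$ be a finitely generated $\mathbb R$-algebra of Krull dimension at most $n$, with $X_A$ compact. Every $f\in A$ that is strictly positive on $X_A$ is a sum of*
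$$c_n=10\cdot2^n+6n+6$$
*squares in $A$.*

On the torus $\mathbb T^2=\{|z|=|w|=1\}$ we obtain a sharp two-variable Fejér–Riesz theorem.

**Theorem 3.** *Let $F$ be an $r\times r$ matrix over $\mathbb C[z^{\pm1},w^{\pm1}]$ that is positive semidefinite on $\mathbb T^2$. Then $F=Q^*Q$ on $\mathbb T^2$ for some $(r+1)\times r$ matrix $Q$ over the same ring. In general $r$ rows do not suffice.*

*In particular, every nonnegative trigonometric polynomial in two variables has the form $|p|^2+|q|^2$, and $P(\mathbb R[\mathbb T^2])=4$.*

For the sphere we deduce $4\le P(\mathbb R[S^2])\le24$. The constants 24, 118 and $c_n$ are not claimed to be optimal, and we do not classify noncompact surfaces.

### Method

Blekherman, Sinn, Velasco and Zhang [BSVZ] study the map $\sigma_k(l_1,\dots,l_k)=\sum l_i^2$ through the ideal $\langle l_1,\dots,l_k\rangle$, which gives the image of its differential. Following Hilbert, they keep $k$ fixed by working at tuples where this image is everything.

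We apply this idea with the degree left free. In every degree there is such a tuple, whose size depends only on the number of variables (Lemma 5). It absorbs an arbitrary polynomial, at the cost of one large explicit term. Compactness and identities in one variable then remove that term. This proves Theorem 2, and a lattice argument gives Theorem 1. Theorem 3 uses the same lattice argument and a separate descent.

## 2. Preliminaries

Write $\Sigma_k$ for the set of sums of $k$ squares in the ring at hand. Clearly $\Sigma_j\Sigma_k\subset\Sigma_{jk}$. The two- and eight-square identities give $\Sigma_2\Sigma_{2k}\subset\Sigma_{2k}$ and $\Sigma_8\Sigma_{8k}\subset\Sigma_{8k}$.

We use two classical facts about $\varphi\in\mathbb R[t]$.

- If $\varphi\ge0$ on $\mathbb R$, then $\varphi=p^2+q^2$.
- If $\varphi\ge0$ on $[0,\infty)$, then $\varphi=p^2+tq^2$.

We also use the Artin–Lang theorem and the real Nullstellensatz [BCR], and the following results.

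- **Pfister** ([Pf]; [Lam, Ch. XI]). Over a field of transcendence degree at most $n$ over $\mathbb R$, every $n$-fold Pfister form represents every nonzero sum of squares. In particular, every sum of squares lies in $\Sigma_{2^n}$.
- **Cassels–Ellison–Pfister** [CEP]. $P(\mathbb R(x,y))=4$.
- **Forster** [Fo]. A projective module of rank $k$ over a Noetherian ring of dimension $d$ is generated by $k+d$ elements.

Finally, if $g^2+\tau=0$ in an $\mathbb R$-algebra, then for every $h$,
$$g^2h=\Big(g\,\frac{h+1}2\Big)^2+\tau\Big(\frac{h-1}2\Big)^2.\tag{1}$$

The next lemma is due to Mahé [Ma]. We include the short proof.

**Lemma 4.** *Let $A$ be a finitely generated $\mathbb R$-algebra of dimension at most $n$. Let $s$ be the even one of the numbers $2^{n+1}+n-1$ and $2^{n+1}+n$.*

*(a) If $X_A=\emptyset$, then $-1\in\Sigma_{2^{n+1}+n-1}$.*

*(b) If $f>0$ on $X_A$, then $f\sigma=1+\tau$ for some $\sigma,\tau\in\Sigma_s$.*

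*Proof.* (a) If $\nu$ is nilpotent, then $1+\nu$ is the square of a unit. So we may assume that $A$ is reduced and nonzero. If $n=0$, then $A$ is a product of copies of $\mathbb C$, and one square suffices.

Let $n\ge1$. The total quotient ring of $A$ is a product of fields, all nonreal by Artin–Lang. Pfister's theorem gives a non-zero-divisor $g\in A$ and $\tau\in\Sigma_{2^n}$ with $g^2+\tau=0$. Induction applied to $A/(g^2)$ gives $-1=\tau'+g^2h$ with $\tau'\in\Sigma_{2^n+n-2}$. By (1), $g^2h\in\Sigma_{2^n+1}$.

(b) The algebra $A[y]/(y^2+f)$ has dimension at most $n$ and no real point. So $-1=\sum_{i=1}^s(a_i+b_iy)^2$ there. Comparing coefficients in the $A$-basis $1,y$ gives $-1=\sum a_i^2-f\sum b_i^2$. ∎

## 3. Regular points of the sum-of-squares map

**Lemma 5.** *Let $e_1,\dots,e_m\ge1$, and let $p\in\mathbb R[y_1,\dots,y_m]$ satisfy $\deg_{y_i}p\le2e_i$ for all $i$. Then for all large $\lambda$,*
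$$p+\lambda\prod_{i=1}^m(1+y_i^{2e_i})\in\Sigma_{2^m}.$$

*Proof.* Let $U$ and $W$ be the spaces of polynomials whose degree in each $y_i$ is at most $e_i$ and at most $2e_i$, respectively. Consider $\sigma_{2^m}:U^{2^m}\to W$ at the tuple
$$l_S=\prod_{i\in S}y_i^{e_i},\qquad S\subset\{1,\dots,m\}.$$
Its value there is $G=\prod(1+y_i^{2e_i})$, and its differential is $(h_S)\mapsto2\sum l_Sh_S$.

A monomial $y^\nu\in W$ equals $l_S$ times a monomial of $U$, where $S=\{i:\nu_i>e_i\}$. So the differential is onto. By the implicit function theorem, the image of $\sigma_{2^m}$ contains $G+p/\lambda$ for all large $\lambda$. ∎

A similar tangent-space computation appears in [FOS]. We now pass to arbitrary algebras.

**Lemma 6.** *Let $x_1,\dots,x_n\in A$ be such that $A$ is integral over $\mathbb R[x_1,\dots,x_n]$. Put $\rho=\prod(1+x_i^2)$. For every $a\in A$ there is $\varphi\in\mathbb R[t]$ with*
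$$\varphi(\rho)+a\in\Sigma_{2^{n+1}+2n+3}.$$

*Proof.* Let $a$ satisfy a monic equation of degree $d\ge1$ over $\mathbb R[x]$. Division with remainder gives $a^{6d}=p(x,a)$ for a polynomial $p(x,y)$ with $\deg_yp<d$. Choose $e\ge1$ with $\deg_{x_i}p\le2e$ for all $i$, and put
$$G=\prod_{i=1}^n(1+x_i^{2e}),\qquad h=1+a^{2d}.$$
Lemma 5, applied to $-p$ in $n+1$ variables, gives $\lambda>0$ with $2\lambda hG-a^{6d}\in\Sigma_{2^{n+1}}$.

Choose $N$ such that $N+t+t^{6d}-(1+t^{2d})^2\ge0$ on $\mathbb R$. We have
$$N+\lambda^2\rho^{2e}+a=(2\lambda hG-a^{6d})+(h-\lambda G)^2+(N+a+a^{6d}-h^2)+\lambda^2(\rho^{2e}-G^2).$$
The first three summands lie in $\Sigma_{2^{n+1}}$, $\Sigma_1$ and $\Sigma_2$.

For the last summand, put $\alpha_i=(1+x_i^2)^{2e}$ and $\beta_i=(1+x_i^{2e})^2$. Then
$$\rho^{2e}-G^2=\sum_{i=1}^n\beta_1\cdots\beta_{i-1}(\alpha_i-\beta_i)\alpha_{i+1}\cdots\alpha_n.$$
Each term is a product of nonnegative univariate polynomials, so it lies in $\Sigma_2$. Hence the sum lies in $\Sigma_{2n}$. ∎

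## 4. Proof of Theorem 2

We follow the outline of Wörmann's algebraic proof of Schmüdgen's theorem (see [BW]): first bound all elements, then treat positive ones. The inductions in that proof lose control of the number of squares. We replace them with Lemma 6 and two explicit identities.

Let $A$ be as in Theorem 2 and $s$ as in Lemma 4. Put
$$m=2^{n+1}+2n+5+2s.$$
By Noether normalization, Lemma 6 applies to $A$. (If $\dim A<n$, take the surplus $x_i$ to be zero.)

**Lemma 7.** *For every $a\in A$ there is a real number $N>0$ with $N+a\in\Sigma_m$.*

*Proof.* By compactness, some positive real multiple $u$ of $\rho$ satisfies $u^2<1$ on $X_A$. Lemma 4 gives
$$(1-u^2)\sigma=1+\tau,\qquad\sigma,\tau\in\Sigma_s.\tag{2}$$
Lemma 6, applied to $a-\sigma$, gives $\varphi\in\mathbb R[t]$ with $\varphi(u)+a-\sigma\in\Sigma_{2^{n+1}+2n+3}$.

Choose $k$ with $2k-2>\deg\varphi$, and put $\Gamma(t)=1+t^2+\dots+t^{2k-2}$. Multiplying (2) by $\Gamma(u)$ gives
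$$\sigma-\Gamma(u)=u^{2k}\sigma+\Gamma(u)\tau.$$
This lies in $\Sigma_{2s}$, since $\Gamma(u)\in\Sigma_2$ and $s$ is even. Choose $N>0$ with $N+\Gamma-\varphi\ge0$ on $\mathbb R$. Then
$$N+a=\big(\varphi(u)+a-\sigma\big)+\big(\sigma-\Gamma(u)\big)+\big(N+\Gamma(u)-\varphi(u)\big)\in\Sigma_m.\qquad∎$$

*Proof of Theorem 2.* By Lemma 4, $f\sigma=1+\tau$ with $\sigma,\tau\in\Sigma_s$. By Lemma 7 there is $N>0$ with
$$N+(1-\sigma^3)f\in\Sigma_m.$$
Choose $T>0$ such that $1+Nt-t^3\le0$ for all $t\ge T$, and an integer $e\ge NT/2$. Define
$$\beta(t)=(1-t/T)^{2e},\qquad\alpha(t)=\frac{1-(1-t^3)\beta(t)}t.$$
Since $\beta(0)=1$, $\alpha$ is a polynomial.

We claim that $\alpha-N\beta\ge0$ on $[0,\infty)$. Indeed,
$$t(\alpha-N\beta)=1-(1+Nt-t^3)\beta.$$
For $t\ge T$ the right side is at least 1. For $0\le t\le T$ it is at least $1-(1+Nt)\exp(-Nt)\ge0$. The claim follows, at $t=0$ by continuity.

For $t<0$ we have $(1-t^3)\beta>1$, so $\alpha>0$. Hence $\alpha\ge0$ on all of $\mathbb R$.

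Multiply the identity $1=\sigma\alpha(\sigma)+(1-\sigma^3)\beta(\sigma)$ by $f$, and use $f\sigma=1+\tau$. This gives
$$f=\alpha(\sigma)\,\tau+\beta(\sigma)\big(N+(1-\sigma^3)f\big)+(\alpha-N\beta)(\sigma).$$
The first summand lies in $\Sigma_2\Sigma_s\subset\Sigma_s$. The second lies in $\Sigma_m$, because $\beta$ is a square. The third has the form $p(\sigma)^2+\sigma q(\sigma)^2$, so it lies in $\Sigma_{s+1}$. The total number of squares is
$$m+2s+1=2^{n+1}+2n+6+4s\le c_n.\qquad∎$$

This bounds the number of squares in the theorems of Schmüdgen [Schm] and Reznick [Re].

**Corollary 8.** *(a) Let $K=\{g_1\ge0,\dots,g_r\ge0\}\subset\mathbb R^n$ be compact, and let $f>0$ on $K$. Then $f=\sum_{S\subset\{1,\dots,r\}}\tau_S\prod_{j\in S}g_j$, where each $\tau_S$ is a sum of $c_n$ squares of polynomials.*

*(b) Let $f$ be a positive definite form in $x_0,\dots,x_n$, and let $q=\sum x_i^2$. For some $N$, the form $q^Nf$ is a sum of $c_n$ squares of forms.*

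*Proof.* (a) Apply Theorem 2 to $\mathbb R[x,y]/(y_1^2-g_1,\dots,y_r^2-g_r)$. Then take the coefficient of 1 in the $\mathbb R[x]$-basis $\{\prod_{j\in S}y_j\}$.

(b) Apply Theorem 2 to $f/q^{(\deg f)/2}$ in the degree-zero part of $\mathbb R[x,1/q]$. This algebra has dimension $n$ and real locus $\mathbb P^n(\mathbb R)$. Then clear denominators. ∎

## 5. Proof of Theorem 1

We first write a nonnegative element as a value of a positive definite form. For a related passage from the function field to the surface, see [DKMV, §3].

Let $B$ be a Noetherian domain with an involution $*$, possibly trivial, and let $K$ be its fraction field. Give $K^k$ the form $\langle x,y\rangle=\sum x_i^*y_i$. A *lattice* is a finitely generated $B$-submodule $L$ that spans $K^k$. Its dual is the lattice
$$L^\#=\{y\in K^k:\langle L,y\rangle\subset B\}.$$

**Lemma 9.** *Let $v_1,\dots,v_r\in K^k$ satisfy $\langle v_i,v_j\rangle\in B$ for all $i,j$. Assume that $B$ is a principal ideal domain, or that $B$ is regular of dimension at most 2 with trivial involution. Then the $v_i$ lie in a projective lattice $L$ with $L=L^\#$.*

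*Proof.* Put $\Lambda=B^k$, so that $\Lambda=\Lambda^\#$. Choose a nonzero $h=h^*\in B$ with all $hv_i\in\Lambda$. The lattice $L_0=h\Lambda+\sum Bv_i$ satisfies $L_0\subset L_0^\#$. Put
$$L_1=L_0+(\Lambda\cap L_0^\#).$$
Then $L_1\subset L_1^\#$.

Over a principal ideal domain, $\#$ is an inclusion-reversing involution on lattices, so it exchanges sums and intersections. By the modular law,
$$L_1^\#=L_0^\#\cap(\Lambda+L_0)=L_1.$$
So $L=L_1$ works.

In the second case take $L=L_1^\#$. Both $L$ and $L^\#$ are duals, hence reflexive. By the first case they agree after localization at every prime of height at most one. So they are equal. Finally, reflexive modules over a regular ring of dimension at most 2 are projective. ∎

**Lemma 10.** *Let $B$ be a finitely generated regular $\mathbb R$-domain of dimension at most 2, with $X_B\ne\emptyset$. Let $F$ be a symmetric $r\times r$ matrix over $B$ that is positive semidefinite on $X_B$. Then $F=V^{\mathsf T}MV$ for matrices $V,M$ over $B$, where $M$ is symmetric of size $4r+2$ and positive definite on $X_B$.*

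*Proof.* Since $B$ is a regular domain, each nonempty open subset of $X_B$ is Zariski dense in $\operatorname{Spec}B$.

Diagonalize $F$ over $K$. The diagonal entries are nonnegative where defined, so by Artin–Lang and Pfister they are sums of four squares. Thus $F$ is the Gram matrix of vectors $v_1,\dots,v_r\in K^{4r}$. Take $L$ as in Lemma 9.

For $x\in L$, the element $\langle x,x\rangle\in B$ is a sum of squares in $K$, so it is nonnegative on $X_B$. The form on each real fibre of $L$ is therefore positive semidefinite. It is nondegenerate because $L=L^\#$. Hence it is positive definite.

By Forster's theorem, $B^{4r+2}\cong L\oplus L'$ for some $L'$. Give $L'$ the restriction of the standard form of $B^{4r+2}$, and give $L$ the form $\langle\ ,\ \rangle$. Let $M$ be the matrix of their orthogonal sum. Take the images of the $v_i$ as the columns of $V$. ∎

**Lemma 11.** *Let $A$ be a finitely generated $\mathbb R$-algebra of dimension at most 2, with $X_A$ compact. Let $M$ be a symmetric $k\times k$ matrix over $A$ that is positive definite on $X_A$, and let $v\in A^k$. Then $v^{\mathsf T}Mv$ is a sum of $60k+k\binom k2$ squares. If $k=6$, then 118 squares suffice.*

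*Proof.* After scaling $M$, we may assume that $M-2I$ is positive definite on $X_A$. By Stone–Weierstrass, its square root can be uniformly approximated on $X_A$ by a matrix $C$ over $A$. So we can write
$$M=C^{\mathsf T}C+2I+2E,\qquad\text{with }\ \eta:=\sum_{i,j}E_{ij}^2<1\ \text{ on }X_A.$$
Let $E_i$ be the rows of $E$, and write $|x|^2=\sum x_j^2$. Expanding shows that
$$v^{\mathsf T}Mv=|Cv|^2+|v+Ev|^2+\sum_{i=1}^k\big(|E_i|^2|v|^2-(E_i\cdot v)^2\big)+(1-\eta)|v|^2.$$
By Lagrange's identity, each term of the sum over $i$ lies in $\Sigma_{\binom k2}$. By Theorem 2, $1-\eta\in\Sigma_{58}$. This gives the first bound.

Now let $k=6$, and regard $E_i$ and $v$ as octonions over $A$. The product $E_i\bar v$ has norm $|E_i|^2|v|^2$ and real part $E_i\cdot v$. So each term of the sum over $i$ lies in $\Sigma_7$. The last summand lies in $\Sigma_{64}\Sigma_8\subset\Sigma_{64}$. The total is $6+6+42+64=118$. ∎

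*Proof of Theorem 1(b).* The ring $A$ is a finite product of regular domains, so we may assume it is a domain. If $X_A=\emptyset$, apply Theorem 2. Otherwise apply Lemma 10 with $r=1$, and then Lemma 11 with $k=6$. ∎

*Proof of Theorem 1(a).* Let $I$ be the ideal of elements vanishing on $X_A$, so that $\dim A/I=\dim X_A$.

Suppose $\dim X_A\ge3$. Then $A/I$ has a localization that is regular local of dimension at least 3, with residue field $\mathbb R$. Such a ring has infinite Pythagoras number [CDLR]. Passing to quotients and localizations cannot increase $P$, so $P(A)=\infty$.

Suppose $\dim X_A\le2$. Let $p_1,\dots,p_l$ generate $I$. By the real Nullstellensatz, there is $e\ge1$ such that every $-p_j^{2e}$ is a sum of squares. By (1), all elements of $J=(p_1^{2e},\dots,p_l^{2e})$ are sums of a bounded number of squares. So it suffices to treat $A/J$, and we may assume $\dim A\le2$.

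By Noether normalization, $A$ is a finite module over $\mathbb R[x,y]$ through some homomorphism $\mathbb R[x,y]\to A$. Fix a column $b\in A^r$ of module generators. Every sum of squares $f\in A$ has the form $b^{\mathsf T}Fb$, where $F=D^{\mathsf T}D$ for some matrix $D$ over $\mathbb R[x,y]$ with $r$ columns.

Lemma 10, applied to $B=\mathbb R[x,y]$, gives $F=V^{\mathsf T}MV$ with $M$ of size $k=4r+2$ and positive definite on $\mathbb R^2$. The image of $M$ over $A$ is positive definite on $X_A$, and $f=(Vb)^{\mathsf T}M(Vb)$. Lemma 11 now gives $P(A)\le60k+k\binom k2$. ∎

## 6. The torus and the sphere

Let $R=\mathbb C[z^{\pm1},w^{\pm1}]$. Let $*$ be the involution that conjugates coefficients and inverts $z$ and $w$. On $\mathbb T^2$ it is complex conjugation, and its fixed ring is $\mathbb R[\mathbb T^2]$. For matrices, $*$ includes transposition.

**Lemma 12.** *Let $k\ge2$, and let $a\in\mathbb C$ with $|a|\ne0,1$. Every matrix in $\mathrm{SL}_k(\mathbb C[w^{\pm1}])$ equals $U(a,w)$ for some $k\times k$ matrix $U$ over $R$ with $U^*U=I$.*

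*Proof.* The ring $\mathbb C[w^{\pm1}]$ is Euclidean. So its group $\mathrm{SL}_k$ is generated by the elementary matrices with off-diagonal entry $cw^j$, for $c\in\mathbb C$ and $j\in\mathbb Z$. We may therefore take $k=2$. Conjugating by the unitary matrix $\operatorname{diag}(w^j,1)$ or its inverse reduces us to lifting elements of $\mathrm{SL}_2(\mathbb C)$.

The elements of $\mathrm{SL}_2(\mathbb C)$ that lift form a subgroup $H$. It contains $\mathrm{SU}(2)$. It also contains $D=\operatorname{diag}(a,a^{-1})$, which lifts to $\operatorname{diag}(z,z^{-1})$. By the singular value decomposition, membership in $H$ depends only on the operator norm.

As $u$ ranges over the connected group $\mathrm{SU}(2)$, the norm of $DuD^{-1}$ takes the value 1 and the value $\max(|a|^2,|a|^{-2})>1$, hence every value between them. Taking powers of positive diagonal matrices in $H$ gives every norm $\ge1$. So $H=\mathrm{SL}_2(\mathbb C)$. ∎

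*Proof of Theorem 3.* Put $k=r+1$, and write
$$z=\frac{1+i\xi}{1-i\xi},\qquad w=\frac{1+it}{1-it}.$$
The fixed field of $*$ in $K=\mathbb C(z,w)$ is $\mathbb R(\xi,t)$.

**Step 1: a factorization over $K$.** Let $a,b\in\mathbb R(\xi,t)$ be nonzero sums of squares. By Pfister's theorem, the quadratic form $\langle1,1,ab,ab\rangle$ represents $a$. Equivalently, the diagonal hermitian form $\langle1,ab\rangle$ over $K$ represents $a$. Comparing determinants gives $\langle a,b\rangle\cong\langle1,ab\rangle$ as hermitian forms.

Diagonalize $F$ over $K$. Its nonzero diagonal entries $a_1,\dots,a_j$ are sums of squares. By repeated use of the isometry above, $\langle a_1,\dots,a_j,a_1\cdots a_j\rangle$ is the standard hermitian form of rank $j+1\le k$. Hence $F$ is the Gram matrix of $r$ vectors in $K^k$.

**Step 2: removing denominators in $w$.** This is a reduction of Cassels–Harder type. Put $K_0=\mathbb C(z)$. Choose $d$ such that all exponents of $w$ in $F$ lie in $[-d,d]$. Then $G=(1+t^2)^dF$ has entries in $K_0[t]$ of degree at most $2d$.

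Since $1+t^2=(1-it)^*(1-it)$, the matrix $G$ is also the Gram matrix of vectors in $K^k$. By Lemma 9, these vectors lie in a $K_0[t]$-lattice $L$ with $L=L^\#$.

For nonzero $y\in K^k$, let $\deg y$ be the largest $t$-degree of an entry. Call the coefficient of $t^{\deg y}$ in the expansion of $y$ at infinity its leading vector. The standard form on $K_0^k$ is anisotropic, as one sees by evaluating on $|z|=1$. So $\deg\langle y,y\rangle=2\deg y$. In particular, $\deg y\ge0$ for all nonzero $y\in L$.

Choose a basis $y_1,\dots,y_k$ of $L$ with $\sum\deg y_j$ minimal, and let $Y$ have these columns. The leading vectors are linearly independent. Otherwise, take a relation among them with coefficients $c_j$, and let $y_l$ have the largest degree among those with $c_j\ne0$. Replacing $y_l$ by $\sum c_jt^{\deg y_l-\deg y_j}y_j$ would lower the sum.

It follows that $\sum\deg y_j=\deg\det Y$. This is zero, because $Y^*Y$ is invertible over $K_0[t]$. Thus all $\deg y_j=0$. The polynomial matrix $Y^*Y$ is therefore constant in $t$, and equals $C^*C$ with $C=Y|_{t=\infty}$.

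Write our vectors as the columns of $YZ$, with $Z$ over $K_0[t]$. Then $G=(CZ)^*(CZ)$. The diagonal entries of $G$ show that $CZ$ has degree at most $d$. Since
$$\frac1{1-it}=\frac{w+1}2,\qquad\frac t{1-it}=\frac{w-1}{2i},$$
the matrix $(1-it)^{-d}CZ$ has entries in $\mathbb C(z)[w]$. Clearing denominators gives
$$gg^*F=Q^*Q,\qquad0\ne g\in\mathbb C[z],\quad Q\in R^{k\times r}.$$

**Step 3: removing the roots of $g$.** This descent is modelled on Seshadri's argument [Se]. It suffices to prove the following claim, and apply it to each root of $g$ in turn.

*Claim.* If $Q^*Q=(z-a)(z-a)^*F_1$ with $F_1$ over $R$, then $F_1=Q_1^*Q_1$ for some $Q_1\in R^{k\times r}$.

If $a=0$, take $Q_1=Q$. If $|a|=1$, then $Q(a,w)=0$ whenever $|w|=1$, and we take $Q_1=Q/(z-a)$.

Otherwise put $b=1/\bar a$. Row operations in $\mathrm{SL}_k(\mathbb C[w^{\pm1}])$ bring $Q(a,w)$ to a matrix whose first $j$ rows are linearly independent and whose other rows vanish, for some $j$. By Lemma 12 we can achieve this by replacing $Q$ with $UQ$, which leaves $Q^*Q$ unchanged.

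Evaluating $Q^*Q$ at $z=a$ gives
$$Q(b,w)^*\,Q(a,w)=0.$$
By linear independence, the first $j$ rows of $Q(b,w)$ vanish. So the first $j$ rows of $Q$ are divisible by $1-\bar az$, and the other rows are divisible by $z-a$. Let $Q_1$ be the result of these divisions. The claim follows from
$$(1-\bar az)(1-\bar az)^*=(z-a)(z-a)^*.$$

**Sharpness.** The case $r=1$ gives $P(\mathbb R[\mathbb T^2])\le4$. The fraction field of $\mathbb R[\mathbb T^2]$ is $\mathbb R(\xi,t)$. So by [CEP], some sum of squares $f\in\mathbb R[\mathbb T^2]$ is not a sum of three squares. If $\operatorname{diag}(f,1,\dots,1)=Q^*Q$ with $Q$ square, then $f=|\det Q|^2\in\Sigma_2$, a contradiction. ∎

**Corollary 13.** *Let $A=\mathbb R[x_1,x_2,x_3]/(x_1^2+x_2^2+x_3^2-1)$. Then $4\le P(A)\le24$.*

*Proof.* The lower bound follows from [CEP], since the sphere is rational.

A sum of squares $f\in A$ has the form $b^{\mathsf T}Fb$, where $b=(1,x_3)^{\mathsf T}$ and $F$ is a positive semidefinite $2\times2$ matrix over $\mathbb R[x_1,x_2]$. Substitute $x_j=\cos\theta_j$. Theorem 3 gives $F=Q^*Q$ with $Q$ of size $3\times2$. Write
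$$Q=\sum_{\epsilon\in\{0,1\}^2}Q_\epsilon(x_1,x_2)\,\sin^{\epsilon_1}\theta_1\,\sin^{\epsilon_2}\theta_2,$$
where the $Q_\epsilon$ are complex polynomial matrices. Averaging over the sign changes $\theta_j\mapsto\pm\theta_j$ gives
$$F=\sum_\epsilon(1-x_1^2)^{\epsilon_1}(1-x_2^2)^{\epsilon_2}\,Q_\epsilon^*Q_\epsilon.$$
In $A$ we have $1-x_j^2\in\Sigma_2$ and $b^{\mathsf T}Q_\epsilon^*Q_\epsilon b\in\Sigma_6$. So $f$ is a sum of four elements of $\Sigma_6$. ∎
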